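# Christofides' algorithm in nearly linear time: an approximation scheme for minimum T-joins

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic $(1+\varepsilon)$-approximation for the minimum-weight $T$-join in an arbitrary graph with $m$ edges and nonnegative weights. It runs in time $2^{O(1/\varepsilon)}\,m\log^{O(1)}n$. Consequently, for every fixed $\varepsilon>0$, metric TSP has a $(3/2+\varepsilon)$-approximation in time nearly linear in the size of the graph defining the metric. This removes the matching bottleneck identified by Chekuri and Quanrud. On sparse graphs, the best ratio previously known in nearly linear time was 2 for both problems.

## 1. Introduction

Let $G$ be a connected simple graph with $n$ vertices, $m$ edges and weights $w\ge0$. For a vertex set $T$ of even size, a *$T$-join* is an edge set whose odd-degree vertices are exactly $T$. Finding a minimum $T$-join is equivalent to finding a minimum perfect matching of $T$ in the shortest-path metric [9]. It is the only expensive step in the Christofides–Serdyukov $3/2$-approximation for metric TSP [5].

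Chekuri and Quanrud [3] approximated the Held–Karp bound in nearly linear time. They asked for faster $3/2$-approximate tours and identified approximate metric matching as a remaining bottleneck to nearly linear time.

### Previous results

To our knowledge, the best bounds were as follows. Here $\tilde O$ hides logarithmic factors, and $W$ bounds the weights when they are integers.

| Problem | Ratio | Time | Source |
|---|---|---|---|
| $T$-join | $1$ | $\tilde O(\min\{m^{3/2},\,mn+n^{5/2}\}\log W)$ | [2, 9] with [8, 12] |
| $T$-join | $1+\varepsilon$ | the same, with $\log(1/\varepsilon)$ for $\log W$ | see [4] |
| $T$-join | $2+o(1)$ | $\tilde O(m)$ | Goemans–Williamson [13], Cole et al. [6] |
| Metric TSP | $2$ | $\tilde O(m)$ | doubling a spanning tree |
| Metric TSP | $3/2+\varepsilon$ | $\tilde O(m/\varepsilon^2+n^{3/2}/\varepsilon^3)$, randomized | Chekuri–Quanrud [4] |

Recent work still uses the factor-2 algorithm when it needs this matching step in nearly linear time [10].

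Two fast matching algorithms do not resolve the question. Duan and Pettie [7] approximate *maximum*-weight matching in linear time, but their ratio is lost in the conversion to minimum-weight perfect matching. The almost-linear algorithm announced in [17] is for maximum *cardinality* matching.

### New results

**Theorem 1.** For $0<\varepsilon\le1$, a $T$-join of weight at most $1+\varepsilon$ times the minimum can be computed deterministically in time $2^{O(1/\varepsilon)}\,m\log^{O(1)}n$. The exponent of the logarithm is an absolute constant.

**Corollary 2.** Within the same time bound one can compute, in the shortest-path metric of $G$:

1. a TSP tour of length at most $3/2+\varepsilon$ times the Held–Karp bound;
2. a $(5/3+\varepsilon)$-approximate Hamiltonian path between two given vertices;
3. a $(1+\varepsilon)$-approximate minimum perfect matching of any even vertex set;
4. a $(1+\varepsilon)$-approximate Chinese postman tour of $G$.

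*Proof.* For 1 and 2, correct the parities of a minimum spanning tree with Theorem 1, and shortcut an Euler tour or trail. With an exact join the ratios are $3/2$ by Wolsey [21] and $5/3$ by Hoogeveen [15]. Our join loses a factor of at most $1+\varepsilon$, and we rescale $\varepsilon$. For 3, decompose the join into trails. For 4, duplicate a join of the odd-degree vertices of $G$ [9]. ∎

Taking $\varepsilon=1/\log\log n$ gives a $(3/2+o(1))$-approximation for metric TSP in $\tilde O(m)$ time.

The dependence on $1/\varepsilon$ is exponential and the constants are large, so the earlier algorithms remain faster for very small $\varepsilon$. We also do not reach the ratio slightly below $3/2$ that is known in polynomial time [16].

### Approach

Our starting point is Bazzi's approach to surface-code decoding [1]. He avoids the complete graph on the terminals by encoding parity locally with Fisher gadgets [11], and he treats the whole code boundary as one gadget. Gadget reductions for $T$-joins are classical (see [2]). Bazzi uses their locality to preserve planarity. We use it to control errors in arbitrary graphs.

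The algorithm has three parts.

- **Match the terminals at one distance scale.** We allow a terminal to stay unmatched at a penalty $\Lambda$. We create an artificial boundary from a small hitting set, after which any two terminals can be joined by three edges without increasing their distance. Toggling an edge changes few gadgets. Hence an approximate matching algorithm returns a partial matching *every subset of which* is nearly optimal (Sections 3 and 4).
- **Remove the matched terminals.** Later paths must still be able to undo parts of the partial matching. We encode those options as a small number of new edges of positive weight (Section 5).
- **Repeat at a larger scale.** A round loses about $\Lambda$ per unmatched terminal. Averaging over scales makes the total loss small (Section 6).

Nearest-vertex lists and hitting sets are borrowed from distance oracles [18, 20]. Averaging over scales is similar to the shifting of weight classes by Gupta and Peng [14].

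## 2. Preliminaries

Auxiliary graphs may have parallel edges. Arithmetic and rounding have unit cost. For integer input weights at most $W$, all numbers used have $O(\log(nW)+1/\varepsilon)$ bits.

Write $\oplus$ for symmetric difference, $\partial J$ for the set of odd-degree vertices of an edge set $J$, and $D$ for distance in $G$. A *matching on $S$* is a set $M$ of disjoint pairs from $S$. It covers the set $V(M)$ and has total distance $D(M)$.

Let $\tau(G,S)$ be the minimum weight of an $S$-join. For $\Lambda>0$ define
$$\varphi(G,S,\Lambda)=\min_J\big(w(J)+\Lambda|\partial J\oplus S|\big).$$
This is nondecreasing in $\Lambda$ and at most $\tau(G,S)$.

**Pairing.** Any edge set $J$ splits in linear time into edge-disjoint cycles and trails, where the trails pair up $\partial J$. Keep the trails with both ends in $S$. They define a matching on $S$ that leaves at most $|\partial J\oplus S|$ vertices uncovered. Indeed, an uncovered vertex either lies in $S\setminus\partial J$ or is paired with a vertex of $\partial J\setminus S$.

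Conversely, a family of pairs gives an edge set by taking the symmetric difference of shortest paths. Therefore
$$\varphi(G,S,\Lambda)=\min_{M\text{ matching on }S}\big(D(M)+\Lambda|S\setminus V(M)|\big),\tag{1}$$
and $\tau(G,S)$ is the minimum of $D(M)$ over perfect matchings on $S$.

We use four known tools.

**Fact A** ([7, 12]; see [8, Section 2]). Suppose a graph has $m$ edges with even integer weights $g(e)\le2B$, where $B$ is a positive integer. In $O(mB)$ time one can find a matching $M$ such that
$$g(M')\le g(M)+2|M'\setminus M|\quad\text{for every matching }M'.$$

To obtain this form, delete the negative edges, start with $M=\emptyset$ and vertex duals $y\equiv B$, and call the procedure SearchOne of [8] $B$ times from all exposed vertices. A call takes $O(m)$ time. It lowers $y$ by one on each vertex that stays exposed, and it lowers no value of $y$ by more.

Write $yz(uv)=y(u)+y(v)+\sum_{Z\ni u,v}z(Z)$, where $z\ge0$ are the blossom duals. Each call preserves three properties:

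- every blossom $Z$ contains $\lfloor|Z|/2\rfloor$ edges of $M$;
- $yz(e)\ge g(e)-2$ for every edge $e$;
- $yz(e)\le g(e)$ for every $e\in M$.

At the end $y\ge0$, and $y=0$ on exposed vertices. Thus $yz(M')\le\sum_v y(v)+\sum_Z z(Z)\lfloor|Z|/2\rfloor=yz(M)$. Cancelling common edges gives Fact A.

**Fact B** ([9]; [19, Chapter 29]). In an undirected graph with real weights and no negative cycle, a shortest simple path between two vertices can be found in polynomial time.

**Fact C** ([18]). Given a vertex set $S$ and $d\le|S|$, one can list $d$ nearest vertices of $S$ for every vertex, with their distances, in $\tilde O(dm)$ time. The algorithm is Dijkstra's on labels (vertex, source), settling at most $d$ sources per vertex. Its parent pointers form a forest on at most $dn$ labels, whose root paths are the corresponding shortest paths.

**Fact D** (greedy hitting set). Suppose each of $k$ sets contains at least an $\alpha$-fraction of the weight of a weighted universe, where $0<\alpha\le1$. Then the greedy algorithm finds a hitting set of size at most $(1+\ln k)/\alpha$, in time nearly linear in the total size of the sets. This holds because some element always hits an $\alpha$-fraction of the remaining sets.

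Finally, the symmetric difference of any family of root paths in a rooted forest can be computed in linear time from subtree parities.

## 3. A solver with local errors

The point of the next lemma is that its error depends on how many edges are changed, and not on the size of the graph.

**Lemma 3.** Let $A$ be a loopless graph with $m$ edges and weights $w\ge0$, and let $S$ be a vertex set. Let $\lambda>0$ and $\Lambda=\Gamma\lambda$ for a positive integer $\Gamma$. Put $\operatorname{cost}(J)=w(J)+\Lambda|\partial J\oplus S|$. In $\tilde O(m\Gamma)$ time one can find an edge set $J$ such that
$$\operatorname{cost}(J)\le\operatorname{cost}(J')+\lambda|J'\setminus J|\quad\text{for every edge set }J'.\tag{2}$$

*Proof.* Isolated vertices contribute a constant, so delete them. Put $h=\lceil\log_2m\rceil$ and $\kappa=10(4h+1)$. Rescale $w,\lambda,\Lambda$ so that $\lambda=2\kappa+2$.

*Gadgets.* Replace each vertex $v$ by a rooted binary tree of depth at most $h$, attaching each incident edge to its own leaf. Mark the root if $v\in S$. The resulting graph $A_3$ has $O(m)$ edges and maximum degree 3.

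Call a vertex of $A_3$ *wrong* for an edge set $I$ if it is marked and has even $I$-degree, or is unmarked and has odd $I$-degree. Let $J$ be the set of original edges in $I$. The tree of $v$ contains an odd number of wrong vertices exactly when $v\in\partial J\oplus S$.

Now replace each vertex $x$ of $A_3$ by a clique with one port for each incident edge. Add one more node if necessary, so that the clique has odd size exactly when $x$ is marked. Each clique has at most four nodes. Each edge of $A_3$ now joins its two ports.

A matching $M$ of this gadget graph contains a set $I(M)$ of edges of $A_3$. The clique of $x$ has an odd number of exposed nodes exactly when $x$ is wrong for $I(M)$.

*Algorithm.* For an original edge $e$, let $f(e)$ be the even integer in $[w(e)+\kappa,\,w(e)+\kappa+2)$. Put $f=0$ on all other edges. Apply Fact A with $g=2\Lambda-f$. Writing $\operatorname{ex}$ for the number of exposed nodes, we get a matching $M$ with
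$$f(M)+\Lambda\operatorname{ex}(M)\le f(M')+\Lambda\operatorname{ex}(M')+2|M'\setminus M|\tag{3}$$
for all matchings $M'$. Let $I=I(M)$, and output the set $J$ of original edges in $I$.

*Analysis.* Fix $J'$. Choose a vertex $t_v$ in the tree of each $v$, taking one that is wrong for $I$ if $v\in\partial J\oplus S$. For every edge $uv\in J\oplus J'$, take the path from $t_u$ through this edge to $t_v$. Let $Q$ be the symmetric difference of these paths. Then
$$|Q|\le(4h+1)|J\oplus J'|,\qquad \partial Q=\{t_v:v\in\partial J\oplus\partial J'\},$$
and the original edges of $I\oplus Q$ are exactly $J'$.

Consider $v\in\partial J\oplus\partial J'$. If $v\in\partial J\oplus S$, passing from $I$ to $I\oplus Q$ repairs $t_v$. Otherwise it creates at most one wrong vertex. So the number of wrong vertices changes by at most the signed quantity
$$\Delta=|\partial J'\oplus S|-|\partial J\oplus S|.$$

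Build a matching $M'$ with $I(M')=I\oplus Q$ as follows. In every clique touched by $Q$, pair up the nodes not used by $I\oplus Q$, leaving at most one exposed. Elsewhere keep $M$. Then $\operatorname{ex}(M')-\operatorname{ex}(M)\le\Delta$. At most $2|Q|$ cliques are touched and each receives at most two edges, so $|M'\setminus M|\le5|Q|$. By (3),
$$0\le f(J'\setminus J)-f(J\setminus J')+\Lambda\Delta+\kappa|J\oplus J'|\le w(J')-w(J)+\Lambda\Delta+(2\kappa+2)|J'\setminus J|.$$
This is (2). ∎

## 4. A partial matching with nearly optimal subsets

In Sections 4 and 5, fix a connected graph $G$, a nonempty even vertex set $S$, and parameters $\Lambda=\Gamma\lambda$ as in Lemma 3.

**Lemma 4.** In time $m\cdot\operatorname{poly}(\Gamma,\log m)$ one can find a matching $N$ on $S$, and for each $ab\in N$ an implicitly represented $a$–$b$ walk in $G$ of length $\ell(ab)$, such that:

- **(a)** $\ell(N)+\Lambda|S\setminus V(N)|\le\varphi(G,S,\Lambda)+3\lambda|S|$;
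- **(b)** $\ell(N')-3\lambda|N'|\le\varphi(G,V(N'),\Lambda)$ for every $N'\subseteq N$.

The symmetric difference of any subfamily of the walks can be computed within the same time bound.

*Proof.* *The artificial boundary.* Put $s=\lceil2m\Gamma(1+\ln n)/|S|\rceil$.

If $s>2m$, let $B(a)$ be the whole vertex set for every $a\in S$, and let $X=\emptyset$. Otherwise run Dijkstra's algorithm from each $a\in S$ until the settled vertices have total degree at least $s$, and let $B(a)$ be the settled set. The edges of the last vertex need not be scanned. Fact D, with degrees as weights, gives a set $X$ meeting every $B(a)$.

In both cases $|X|\le|S|/\Gamma$. The shortest-path trees on the sets $B(a)$ have total size at most $s|S|$ and take $\tilde O(s|S|)=\tilde O(m\Gamma)$ time to build.

Form $A$ from $G$ by adding a *spoke* $au$ of weight $D(a,u)$ for each $a\in S$ and $u\in B(a)\setminus\{a\}$. Form $A/X$ by identifying $X$ to one vertex and deleting loops. Let $\pi(Z)$ be the image of a vertex set $Z$, with multiplicities taken modulo 2. Then $\pi$ respects $\oplus$, and
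$$|\pi(Z)|\le|Z|\le|\pi(Z)|+|X|.$$

*Three edges suffice.* We claim that the images of any $a,b\in S$ are joined in $A/X$ by a walk of at most three edges and weight at most $D(a,b)$. Take a shortest $a$–$b$ path in $G$.

If it has a vertex $v$ outside $B(a)\cup B(b)$, then $a$ and $b$ have spokes to $X$ of weights at most $D(a,v)$ and $D(b,v)$. Use these two spokes. Otherwise let $u$ be the last vertex of the path in $B(a)$. If $u=b$, use the spoke $ab$. If not, the next vertex $u'$ lies in $B(b)$, and we use the spoke $au$, the edge $uu'$ and the spoke $u'b$. Steps with identical ends are omitted. This proves the claim.

Hence every matching $M$ on $S$ gives an edge set $Q(M)$ of $A/X$ with
$$|Q(M)|\le3|M|,\qquad w(Q(M))\le D(M),\qquad\pi(\partial Q(M))=\pi(V(M)).$$
Here and below, $\partial$ is taken in $A$.

*The matching.* Apply Lemma 3 to $A/X$ and $\pi(S)$, so that $\operatorname{cost}(J)=w(J)+\Lambda|\pi(\partial J\oplus S)|$. View its output $J$ as an edge set of $A$ and apply the pairing procedure of Section 2. Let $N$ be the resulting matching, and let $\ell(ab)$ be the weight of the trail for $ab$.

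Expanding spokes turns these trails into walks in $G$. Spokes are root paths in the stored trees, so symmetric differences can be computed as claimed.

*Proof of (a).* Let $M$ attain (1), and use (2) with $J'=Q(M)$. We get
$$\ell(N)+\Lambda|S\setminus V(N)|\le w(J)+\Lambda|\partial J\oplus S|\le\operatorname{cost}(J)+\Lambda|X|\le\varphi(G,S,\Lambda)+\tfrac32\lambda|S|+\lambda|S|.$$

*Proof of (b).* Let $P\subseteq J$ be the union of the trails of $N'$. Let $M$ attain (1) for the set $V(N')$, so $|M|\le|N'|$. Put $J'=(J\setminus P)\oplus Q(M)$. Then
$$\operatorname{cost}(J')\le\operatorname{cost}(J)-\ell(N')+D(M)+\Lambda|V(N')\setminus V(M)|.$$
Also $|J'\setminus J|\le3|N'|$. Now (2) gives (b). ∎

## 5. Removing the matched terminals

**Proposition 5.** Let $K$ be a positive integer. In time $m\cdot\operatorname{poly}(\Gamma,K,\log m)$ one can compute a number $c\ge0$, an even set $S'\subseteq S$, and a graph $G'$ obtained from $G$ by adding $O(nK\Gamma^2\log n)$ edges of positive weight, such that the following hold.

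- **(I)** $c+\Lambda|S'|\le\varphi(G,S,\Lambda)+3\lambda|S|$.
- **(II)** Any edge set $J'$ of $G'$ can be converted, within the same time bound, into an edge set $J$ of $G$ with $\partial J\oplus S=\partial J'\oplus S'$ and $w(J)\le w(J')+c$.
- **(III)** $\tau(G',S')+c\le(1+7/K)\,\tau(G,S)+18\Lambda|S'|+38\lambda|S|$.

Take $N$ from Lemma 4, and set $c=\ell(N)$ and $S'=S\setminus V(N)$. Then (I) is Lemma 4(a). The rest of this section constructs $G'$ and proves (II) and (III).

### 5.1 A signed graph

Define a graph $\Sigma$ on $S$, with weights $\sigma$ and two kinds of edges:

- a *link* $ab$ of weight $D(a,b)$, for every pair of distinct $a,b\in S$;
- an additional *refund* edge $ab$ of weight $3\lambda-\ell(ab)$, for every $ab\in N$.

Using a refund means giving up that pair of $N$. The algorithm never builds all of $\Sigma$.

**Lemma 6.** The graph $\Sigma$ has no negative cycle, and every simple path in it has weight at least $-2\Lambda$. Every refund $ab$ satisfies $D(a,b)\le5\Lambda$. Every edge $e=ab$ of $\Sigma$ satisfies $D(a,b)\le\sigma(e)+7\Lambda$.

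*Proof.* Let an edge set $F$ of $\Sigma$ consist of links $F_0$ and refunds $N'$. Then $\partial F_0\oplus V(N')=\partial F$. Replace the links by shortest paths in $G$ and apply Lemma 4(b):
$$\ell(N')-3\lambda|N'|\le\varphi(G,V(N'),\Lambda)\le D(F_0)+\Lambda|\partial F|.$$
So $\sigma(F)\ge-\Lambda|\partial F|$, which proves the first sentence.

For a single refund this gives $D(a,b)\le\ell(ab)\le2\Lambda+3\lambda\le5\Lambda$. The last claim follows for refunds because $\sigma(e)\ge-2\Lambda$, and it is trivial for links. ∎

Several paths may claim the same refund, so their symmetric difference can weigh more than their total weight. The next lemma resolves all such conflicts at a fixed price per path.

**Lemma 7.** Given simple paths $P_1,\dots,P_k$ in $\Sigma$, one can find $F\subseteq\bigcup_iP_i$ with
$$\partial F=\bigoplus_i\partial P_i,\qquad\sigma(F)\le\sum_i\sigma(P_i)+14\Lambda k,$$
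in time nearly linear in their total number of edges.

*Proof.* Start with a forest $\Phi$ consisting of the at most $2k$ path endpoints as isolated vertices. Process each $P_i$ from its first vertex by repeating two steps:

1. Skip ahead to the last vertex of $P_i$ in the component of $\Phi$ containing the current vertex. Stop if this is the end of $P_i$.
2. Follow $P_i$ to its next vertex in $\Phi$, and add this segment to $\Phi$.

An added segment joins two different components through new interior vertices. So $\Phi$ remains a forest, and at most $2k$ segments are added in total. Hence at most $3k$ subpaths are skipped. Each has weight at least $-2\Lambda$, so
$$\sigma(\Phi)\le\sum_i\sigma(P_i)+6\Lambda k.$$

The two ends of each $P_i$ now lie in one component. Therefore $\Phi$ has a subset $F$ with the required boundary, computable from subtree parities.

Every leaf of $\Phi$ is a path endpoint, so $\Phi$ has at most $2k$ vertices of degree at least 3. Cutting at these vertices and at the path endpoints splits $\Phi$ into at most $4k$ simple paths. Each is contained in $F$ or edge-disjoint from it. Thus $\sigma(F)\le\sigma(\Phi)+8\Lambda k$.

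For the running time, maintain components by union–find. Before processing $P_i$, scan it once to record the last position at which each component occurs. ∎

### 5.2 The shortcuts

Put
$$d=\min\{\,|S|,\ \lceil42K\Gamma^2(1+\ln n)\rceil\,\}.$$
Using Fact C, give every $u\in S$ a list of $d$ nearest vertices of $S$. Let $\Sigma^0\subseteq\Sigma$ consist of all refunds and all links from a vertex to a member of its list.

For each $a\in S$, grow sets $U_1\subset\dots\subset U_d$ with $|U_i|=i$, starting from $U_1=\{a\}$. Given $U_i$ with $i<d$, proceed as follows.

1. For $u\in U_i$, let $\delta_i(u)$ be the least weight of a simple $a$–$u$ path in the induced graph $\Sigma^0[U_i]$.
2. Call an edge $e=uv$ a *candidate* if $u\in U_i$, $v\notin U_i$, and $e$ is a refund or a link to a member of the list of $u$. Candidates exist because lists have $d>i$ entries.
3. Choose a candidate minimizing $\delta_i(u)+\sigma(e)$. Call this minimum $\rho_i$, and put $U_{i+1}=U_i\cup\{v\}$.

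Write $U(a)=U_d$, $\Sigma_a=\Sigma^0[U(a)]$ and $\rho(a)=\max(0,\rho_1,\dots,\rho_{d-1})$.

For each $u\in U(a)\setminus\{a\}$, find a shortest simple $a$–$u$ path $P_{au}$ in $\Sigma_a$. Add to $G$ a *shortcut* edge $au$ of weight
$$\sigma(P_{au})+14\Lambda.$$
This weight is positive by Lemma 6. The resulting graph is $G'$, and we write $D'$ for its distances.

There are at most $nd$ shortcuts. By Lemma 6 and Fact B, the work for each $a$ is $\operatorname{poly}(d)$. So $G'$ has the size and construction time claimed in Proposition 5.

**Lemma 8.** For every $a\in S$:

- **(a)** $D'(a,u)\le\rho(a)+14\Lambda$ for all $u\in U(a)$;
- **(b)** every simple path $P$ in $\Sigma$ that starts at $a$ and is not contained in $\Sigma_a$ has $\sigma(P)\ge\rho(a)-2\Lambda$.

*Proof.* The vertex added at step $i$ is reached by a simple path of weight $\rho_i$ in $\Sigma_a$. This gives (a).

For (b), fix $i<d$. Let $e=uv$ be the first edge of $P$ outside $\Sigma^0[U_i]$. Then $u\in U_i$, and the part of $P$ before $e$ has weight at least $\delta_i(u)$.

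If $e$ is a refund or $v$ is on the list of $u$, then $v\notin U_i$ and $e$ is a candidate. Otherwise $e$ is a link, and the list of $u$ contains some $v'\notin U_i$ with $D(u,v')\le\sigma(e)$. In both cases the prefix of $P$ ending with $e$ has weight at least $\rho_i$.

The rest of $P$ has weight at least $-2\Lambda$. So $\sigma(P)\ge\rho_i-2\Lambda$ for every $i<d$. Since also $\sigma(P)\ge-2\Lambda$, (b) follows. ∎

### 5.3 Proof of (II)

Let $J_0$ be the set of edges of $J'$ that belong to $G$. Apply Lemma 7 to the paths $P_{au}$ of the shortcuts in $J'$. Each shortcut includes the surcharge $14\Lambda$, so we obtain $F\subseteq\Sigma^0$ with
$$\partial F=\partial J'\oplus\partial J_0,\qquad\sigma(F)\le w(J')-w(J_0).$$

Let $F$ consist of links $F_0$ and refunds $N'$. Define $J$ as the symmetric difference of $J_0$, the shortest paths of the links in $F_0$, and the walks of the pairs in $N\setminus N'$. Fact C and Lemma 4 let us compute $J$ within the time bound. Then
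$$\partial J=\partial J_0\oplus\partial F\oplus V(N)=\partial J'\oplus S\oplus S',$$
$$w(J)\le w(J_0)+D(F_0)+c-\ell(N')\le w(J_0)+\sigma(F)+c\le w(J')+c.\qquad∎$$

### 5.4 Proof of (III)

Write $\tau=\tau(G,S)$. In $\Sigma$, take the links of an optimal perfect matching on $S$ together with all refunds. These edges have total weight at most $\tau-c+\frac32\lambda|S|$. They form vertex-disjoint cycles and $|S'|/2$ paths that pair up $S'$.

Discard the cycles, which have nonnegative weight. Cut the paths into *pieces* of at most $\Gamma$ edges, using as few pieces as possible. If there are $q$ pieces, then
$$q\le\frac{|S'|}2+\frac{|S|}\Gamma,\qquad\sum_{\text{pieces }P}\sigma(P)\le\tau-c+\tfrac32\lambda|S|.\tag{4}$$

We will build a family of vertex pairs in which exactly the vertices of $S'$ occur an odd number of times. Its total $D'$-distance is an upper bound on $\tau(G',S')$.

Put $R=K\Gamma\Lambda$. Give a piece $P$ with ends $a,b$ the first of the following types that applies.

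**Type 1: the links of $P$ have total weight greater than $R$.** Use the pair $ab$. By Lemma 6, $D'(a,b)\le\sigma(P)+7\Gamma\Lambda$. There are at most $\tau/R$ such pieces, so their total excess is at most $7\tau/K$.

**Type 2: $P$ consists of a path from $a$ in $\Sigma_a$, then at most one edge, then a path to $b$ in $\Sigma_b$.** Either path may be trivial. Use the pair $ab$. Replace the two paths by shortcuts and apply Lemma 6 to the middle edge. This gives
$$D'(a,b)\le\sigma(P)+35\Lambda.$$

**Type 3: all other pieces.** If $d=|S|$, then $\Sigma_a=\Sigma$ and there are none. Otherwise Fact D gives a set $Y\subseteq S$ meeting every $U(a)$, with
$$|Y|\le\frac{(1+\ln n)|S|}{d}\le\frac{|S|}{42K\Gamma^2}.$$
Choose $y_a\in Y\cap U(a)$ for each $a\in S$.

Write $P=P_1P_2$, where $P_1$ is the shortest prefix not contained in $\Sigma_a$. Since $P$ is not of type 2, this prefix exists and $P_2$ is not contained in $\Sigma_b$. Lemma 8(b), applied from both ends, gives $\sigma(P)\ge\rho(a)+\rho(b)-4\Lambda$.

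Use the two pairs $ay_a$ and $by_b$. By Lemma 8(a),
$$D'(a,y_a)+D'(b,y_b)\le\sigma(P)+32\Lambda.\tag{5}$$

It remains to correct the parities on $Y$. Form a multigraph on $Y$ with one edge $y_ay_b$ for every type 3 piece. Adding all these pairs would make the parities right. Deleting loops and cycles does not change parities, so a forest of at most $|Y|$ of these pairs suffices.

A type 3 piece has links of total weight at most $R$ and at most $\Gamma$ refunds. Hence
$$\sigma(P)\le R+3\lambda\Gamma\le4R,\qquad D(a,b)\le R+5\Lambda\Gamma\le6R.$$
Together with (5) and the triangle inequality, this gives $D'(y_a,y_b)\le42R$. So the forest costs at most $42R|Y|\le\lambda|S|$.

Adding all contributions,
$$\tau(G',S')\le\sum_P\sigma(P)+\frac{7\tau}K+35\Lambda q+\lambda|S|.$$
Substituting (4) proves (III) and completes the proof of Proposition 5. ∎

## 6. Proof of Theorem 1

Assume $T\ne\emptyset$, and let $\mathrm{OPT}=\tau(G,T)$.

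**A rough estimate.** Compute a minimum spanning tree and the unique $T$-join inside it. Let $\mu$ be the weight of the heaviest edge of this join. That edge is a lightest edge across its fundamental cut. The cut has an odd number of terminals on each side, so every $T$-join crosses it. Therefore
$$\mu\le\mathrm{OPT}\le n\mu.$$
If $\mu=0$, output the tree join. Otherwise put
$$\theta=\mu/n,\qquad H=\lceil500/\varepsilon\rceil,\qquad L=\lceil2\log_2n/H\rceil,\qquad K=7LH.$$

**Algorithm.** Start with $(G_1,S_1)=(G,T)$. For $j=1,\dots,L$:

1. Put $\lambda_j=2^{(j-2)H}\theta$.
2. Run Proposition 5 on $(G_j,S_j)$ with accuracy $\lambda_j$, once for each of the $H$ penalties $\Lambda=2^i\theta$ with $jH\le i<(j+1)H$.
3. Keep the run minimizing $\Lambda|S'|$. Call its penalty $\Lambda_j$ and its output $c_j,S_{j+1},G_{j+1}$.

If $S_j=\emptyset$, a run changes nothing and has $c=0$. After level $L$, take the empty edge set in $G_{L+1}$ and convert it back through all levels using (II).

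The output has boundary $T\oplus S_{L+1}$ and weight at most $C=\sum_jc_j$. We show that $S_{L+1}=\emptyset$ and $C\le(1+\varepsilon)\mathrm{OPT}$.

Write
$$\tau_j=\tau(G_j,S_j),\quad\varphi_j(t)=\varphi(G_j,S_j,t),\quad r_j=\Lambda_j|S_{j+1}|,\quad x_j=\lambda_j|S_j|.$$
Let $r$ and $x$ be the sums of the $r_j$ and of the $x_j$ over $1\le j\le L$.

**Accuracy errors.** We have $x_1\le2^{-H}\mu$. For $j\ge2$ we have $\lambda_j\le2^{-H}\Lambda_{j-1}$, so $x_j\le2^{-H}r_{j-1}$. Hence
$$x\le2^{-H}(\mathrm{OPT}+r)\le\frac{\mathrm{OPT}+r}{38H}.\tag{6}$$

**Total cost.** Put $\Psi_j=\tau_j+\sum_{i<j}c_i$, so $\Psi_1=\mathrm{OPT}$. By (III),
$$\Psi_{j+1}\le\Big(1+\frac1{LH}\Big)\Psi_j+18r_j+38x_j.$$
Now $(1+1/(LH))^L\le1+2/H$, while $C\le\Psi_{L+1}$ and $\tau_L\le\Psi_L$. Using (6), we obtain
$$\max(C,\tau_L)\le\Big(1+\frac2H\Big)\Big(\Big(1+\frac1H\Big)\mathrm{OPT}+19r\Big).\tag{7}$$

**Penalties.** By (II), every run at level $j$ satisfies
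$$\varphi_j(t)\le c+\varphi(G',S',t)\le c+t|S'|\qquad\text{for all }t>0.\tag{8}$$
Take $t=\Lambda/2$ and compare with (I):
$$\Lambda|S'|\le2\big(\varphi_j(\Lambda)-\varphi_j(\Lambda/2)\big)+6x_j.$$
The differences telescope over the $H$ penalties. If $\bar\Lambda_j$ is the largest penalty tried at level $j$, the selected run therefore satisfies
$$r_j\le\frac2H\,\varphi_j(\bar\Lambda_j)+6x_j.\tag{9}$$

For $j<L$ we have $\bar\Lambda_j\le\Lambda_{j+1}$. Applying (8) at levels $j$ and $j+1$ gives
$$\varphi_j(\bar\Lambda_j)\le\varphi_j(\Lambda_{j+1})\le c_j+\varphi_{j+1}(\Lambda_{j+1})\le c_j+c_{j+1}+r_{j+1}.$$
For $j=L$, use $\varphi_L(\bar\Lambda_L)\le\tau_L$. Summing (9) yields
$$r\le\frac2H(2C+r+\tau_L)+6x.$$

Since $H\ge500$, (7) gives $2C+r+\tau_L\le4\,\mathrm{OPT}+59r$. With (6) we get $r\le(9\,\mathrm{OPT}+119r)/H$, and so
$$r\le\frac{12}H\,\mathrm{OPT}.\tag{10}$$

**Correctness.** By (10),
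$$\Lambda_L|S_{L+1}|\le r<\mathrm{OPT}\le n^2\theta\le\Lambda_L.$$
Thus $S_{L+1}=\emptyset$, and the output is a $T$-join. By (7) and (10), its weight is at most
$$C\le\Big(1+\frac2H\Big)\Big(1+\frac{229}H\Big)\mathrm{OPT}\le(1+\varepsilon)\,\mathrm{OPT}.$$

**Running time.** In every run, $\Gamma=\Lambda/\lambda_j$ is an integer at most $2^{3H}$, and $K=O(H+\log n)$. A level adds no vertices and at most $2^{O(H)}n\log^2n$ edges. So every $G_j$ has at most $m+2^{O(H)}n\log^3n$ edges.

There are $LH=O(H+\log n)$ runs and $L$ conversions. By Proposition 5, the total time is $2^{O(H)}m\log^{O(1)}n=2^{O(1/\varepsilon)}m\log^{O(1)}n$. ∎

It remains open whether the dependence on $1/\varepsilon$ can be made polynomial.
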